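# Universal quadratic forms of bounded rank: finiteness in every degree except two and four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$ and $d\ne4$. We prove that for every $r$, only finitely many totally real fields of degree $d$ admit a universal quadratic form of rank $r$. The same holds for quartic fields without a quadratic subfield. The result extends to arbitrary orders, and to forms required only to represent a residue class to a fixed modulus. Degree two is a known exception. We show that, for orders, degree four is an exception too.

## 1. Introduction

The 290-theorem of Bhargava and Hanke [BH] characterizes the positive definite integer-valued forms that represent every positive integer. DeBenedetto and Rouse [DR] did the same for the integers coprime to $3$. There, three variables suffice and 31 numbers must be tested. Over number fields, the basic question is how many variables such forms need.

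Let $\mathcal O$ be an order of discriminant $\Delta$ in a totally real field $K$ of degree $d$. A *quadratic $\mathcal O$-lattice of rank $r$* is a finitely generated $\mathcal O$-module $L$ spanning $K^r$, with a totally positive definite quadratic form $Q$ such that $Q(L)\subset\mathcal O$. This includes all positive definite $\mathcal O$-valued forms in $r$ variables, classical or not. The lattice is *universal* if it represents every totally positive element of $\mathcal O$. Let $R(K)$ be the least rank of a universal lattice over the maximal order.

### Previous results

*Finiteness in small rank.* Kala and Yatsyna [KY2] proved that in each degree only finitely many fields have a universal ternary form. Kala, Kominers, Oller and Yatsyna [KKOY] proved Kitaoka's conjecture: only three totally real fields, over all degrees, have a universal classical ternary form. Kim, Kim and Park [KKP] proved that only finitely many real quadratic fields have $R(K)\le7$, whereas Kim [Ki] found infinitely many with $R(K)\le8$. According to [KKOY], in higher degree "the analogous questions for small ranks remain wide open."

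*Large rank in families.* Blomer and Kala [BK] showed that $R(K)$ is unbounded in degree two. Kala, Yatsyna and Żmija [KYZ] showed that the quadratic fields with $R(K)\le r$ have density zero. After work on higher degrees [Y1, KT, Ka, Man, KM], Yatsyna [Y2] proved unboundedness in every degree $d\ge2$, using cyclic fields of prime conductor. Oller [Ol] obtained power lower bounds for all cubic fields of unit signature rank three, for almost all those of signature rank two, and for primitive fields whose codifferent has a totally positive generator.

These results leave open, in every degree $d\ge3$, whether there is an infinite family of bounded rank like Kim's.

### New results

**Theorem 1.** *Let $d\ge3$ and $d\neq4$. For every $r$, only finitely many totally real fields of degree $d$ have $R(K)\le r$. The same holds for totally real quartic fields with no quadratic subfield.*

Thus $R(K)\to\infty$ with the discriminant, with no hypothesis on units or on the different, and with no exceptional set. We prove a stronger statement.

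**Theorem 2.** *Fix integers $d\ge3$ and $r,m\ge1$, and a real number $B\ge1$. Consider the orders $\mathcal O$ in totally real fields of degree $d$. If $d=4$, exclude fields with a quadratic subfield. Only finitely many of these orders carry a quadratic lattice $L$ of rank at most $r$ with the following property:*

$(*)$ *For some $\gamma\in\mathcal O$, the lattice $L$ represents every totally positive $\alpha\in\gamma+m\mathcal O$ with $N(\alpha)>B\sqrt\Delta$.*

The exclusion in degree four is necessary.

**Theorem 3.** *Infinitely many totally real quartic fields contain an order with a universal diagonal form in $12$ variables.*

Together with Kim's family, this gives a complete answer for orders.

**Corollary 4.** *Let $d\ge2$. There is an infinite family of totally real orders of degree $d$ with universal forms of bounded rank if and only if $d=2$ or $d=4$.*

Theorem 2 has two further consequences for the orders it covers.

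* It applies to forms representing all totally positive elements coprime to $m$, as in [DR]. If $S_0$ is a finite test set for this property, then $\sum_{\alpha\in S_0}\alpha X_\alpha^2$ has the property. So $|S_0|\to\infty$ with $\Delta$.
* The number of additively indecomposable totally positive elements, up to totally positive units, tends to infinity with $\Delta$. Indeed, every sum of squares in $\mathcal O$ is a sum of at most $g(d)$ squares, for some function $g$ [KY1]. So $N$ classes of indecomposables give a universal form of rank at most $2^dg(d)N$.

Three limitations should be noted. The proof uses compactness and gives no rate of growth. The degree is fixed throughout. The orders in Theorem 3 are maximal whenever an explicit element of $\mathbb Z[\frac{1+\sqrt5}2]$ is squarefree, but we do not prove that this happens infinitely often.

### Method

We study limits of the lattices $\mathcal O\subset\mathbb R^d$ under diagonal rescaling. Property $(*)$ in bounded rank has two effects: every large box with a corner at the origin contains a totally positive element, and all limit lattices are algebraic up to rescaling (§2). The second fact produces a closed orbit of the diagonal group. An isolation argument in the style of Cassels and Swinnerton-Dyer [CS], together with a construction of empty boxes (§3), shows that this orbit comes from a product of real quadratic fields (§4). Empty boxes then show that there are at most two factors (§5).

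## 2. Two consequences of $(*)$

Let $A$ be the group of positive diagonal $d\times d$ matrices, identified with the cone $C=(0,\infty)^d$. Lattices in $\mathbb R^d$ have full rank and arbitrary covolume. Convergence $x_n\to x$ means that $x_n=g_nx$ for matrices $g_n\to1$. A subspace is *rational* for $x$ if it is spanned by vectors of $x$. A linear form is *rational* if its values on $x$ are rational. We write $\|\cdot\|$ for the maximum norm and $\mathbb R^J$ for the coordinate subspace indexed by $J$.

**Standing assumption (§§2–5).** We have $d\ge3$ and an infinite sequence of pairwise non-isomorphic totally real orders $\mathcal O_n$ of degree $d$. Each carries a quadratic lattice $(L_n,Q_n)$ of rank $r$ satisfying $(*)$, with $m$ and $B$ fixed.

We will show that $d=4$ and that infinitely many of the fraction fields have a quadratic subfield. This implies Theorem 2.

Identify $\mathcal O_n$ with its Minkowski image $\Lambda_n\subset\mathbb R^d$, of covolume $\sqrt{\Delta_n}$. The rational linear forms on $\Lambda_n$ are the maps $\alpha\mapsto\operatorname{Tr}(\delta\alpha)$. Hence:

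**(N)** For a lattice in $A\Lambda_n$, no nonzero lattice vector has a zero coordinate, and no nonzero rational linear form has a zero coefficient.

For $y=a\alpha$ with $a\in A$, the norm condition in $(*)$ reads $\prod y_i>B\operatorname{covol}(a\Lambda_n)$.

Let $\mathcal X$ be the set of lattices that are limits, along a subsequence, of $a_n\Lambda_n$ with $a_n\in A$. It is closed and $A$-invariant.

The first lemma combines Voronoi's perfection argument with a count of short vectors of a twisted trace form. The latter idea is used in [Y1, KT].

**Lemma 5.** *There is $H=H(d,r,m,B)$ such that every $\Lambda\in A\Lambda_n$ meets every open box $\prod_i(0,t_i)$ of volume greater than $H\operatorname{covol}(\Lambda)$.*

*Proof.* The assertion is $A$-invariant, so take $\Lambda=\Lambda_n$. For $a\in C$ put
$$\mu(a)=\min_{y\in\Lambda\cap C}\sum_i a_iy_i .$$
Locally this is a minimum of finitely many linear functions. The function $\mu(a)^d/\det a$ is invariant under scalars and totally positive units. By Dirichlet's unit theorem it attains its maximum, say at $a$ with $\mu(a)=1$.

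The vectors attaining $\mu(a)$ span $\mathbb R^d$. Otherwise take $z\ne0$ orthogonal to all of them. For small $\tau\ne0$ we have $\mu(a\pm\tau z)=1$ and $\det(a+\tau z)\det(a-\tau z)<(\det a)^2$, contradicting maximality.

So $a\Lambda$ contains $d$ independent positive vectors with coordinate sum $1$. Hence $V=\operatorname{covol}(a\Lambda)\le1$, and $ma\Lambda$ has a fundamental domain inside $[0,dm]^d$. Put $D=B+dm+1$. Cover the unit cube $(D-1,D)^d$ by the translates of this domain by points of $a\gamma+ma\Lambda$. This shows that the coset has at least $1/(m^dV)$ points in $(B,D)^d$. By $(*)$, each of them equals $aQ_n(v)$ for some $v\in L_n$.

The coordinate sum $q(v)$ of $aQ_n(v)$ is a positive definite real form on $L_n\cong\mathbb Z^{rd}$, with minimum at least $1$. By packing balls of radius $1/2$, at most $(1+2\sqrt{dD})^{rd}$ vectors have $q(v)\le dD$. Therefore
$$1/V\le H:=m^d(1+2\sqrt{dD})^{rd}.$$

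Finally, if $\prod(0,t_i)$ misses $\Lambda$, then $\mu(t_1^{-1},\dots,t_d^{-1})\ge1$. By maximality, $\prod t_i\le1/\det a=\operatorname{covol}(\Lambda)/V$. ∎

**Lemma 6.** *The set $\mathcal X$ is a countable union of $A$-orbits.*

*Proof.* Let $x\in\mathcal X$, with $a_n\Lambda_n=g_nx$ and $g_n\to1$. We pass to subsequences freely. Let $q_n$ be the coordinate sum of $a_nQ_n$. Its minimum on $L_n\setminus\{0\}$ is bounded away from zero, because $a_nQ_n$ takes values in $g_nx\cap C$ there.

Choose a Minkowski-reduced $\mathbb Z$-basis $v_{n,1},\dots,v_{n,rd}$ for $q_n$. By reduction theory [Ca, Ch. 12], there is $c>0$, depending only on $rd$, such that
$$q_n\Big(\sum_i\xi_iv_{n,i}\Big)\ge c\sum_i\xi_i^2\,q_n(v_{n,i})\qquad(\xi_i\in\mathbb R).\tag{1}$$
We may assume that $q_n(v_{n,i})$ is bounded for $i\le s$ and tends to infinity for $i>s$. Identify the $\mathbb Z$-span of the first $s$ basis vectors with $\mathbb Z^s$.

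The quadratic maps $g_n^{-1}a_nQ_n:\mathbb Z^s\to x$ have bounded coefficients in the discrete group $x$. We may therefore assume that they all equal one map $\Phi=(\Phi_1,\dots,\Phi_d)$. Since $\Phi=\lim a_nQ_n$ on $\mathbb Z^s$, each $\Phi_j$ is positive semidefinite. By (1), $\sum\Phi_j$ is positive definite.

We may also assume that the residue classes in $(*)$ correspond to one coset of $mx$ in $x$. Let $y\in C$ be a point of this coset with $\prod y_i>B\operatorname{covol}(x)$. For large $n$, property $(*)$ gives $g_ny=a_nQ_n(v)$ for some $v\in L_n$. As $q_n(v)$ is bounded, (1) forces $v\in\mathbb Z^s$ for large $n$. Thus $y\in\Phi(\mathbb Z^s)$.

The rays through these points $y$ are dense in $C$. The map $\Phi:\mathbb R^s\to\mathbb R^d$ is homogeneous and proper, so its image is a closed cone. It therefore contains every standard basis vector $e_i$.

Fix $i$ and choose $w\in\mathbb R^s$ with $\Phi(w)=e_i$. Let $S_j$ be the symmetric matrix of $\Phi_j$. Semidefiniteness gives $S_jw=0$ for $j\ne i$. For a linear form $\lambda(z)=\sum\lambda_jz_j$ that is rational for $x$, the matrix $S_\lambda=\sum\lambda_jS_j$ is rational. Fix one such form $\kappa$ with all $\kappa_j>0$. Then $S_\kappa$ is invertible, and
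$$S_\kappa^{-1}S_\lambda w=(\lambda_i/\kappa_i)\,w .$$
So $\lambda(e_i/\kappa_i)$ is algebraic for every rational $\lambda$. In other words, each $e_i/\kappa_i$ has algebraic coordinates in a basis of $x$. Hence $\operatorname{diag}(\kappa_1,\dots,\kappa_d)\,x$ has a basis with algebraic entries. There are only countably many such lattices. ∎

In particular:

**(B)** The set $\mathcal X$ is a countable union of compact sets $\Omega y$, with $\Omega\subset A$ compact and $y\in\mathcal X$. By Baire's theorem, every nonempty closed $Z\subset\mathcal X$ has a nonempty relatively open subset contained in one of them.

## 3. Empty boxes

Fix an ordered partition $J_1,\dots,J_k$ of $\{1,\dots,d\}$ into *blocks*, and put $J_{>l}=J_{l+1}\cup\dots\cup J_k$. A lattice $x$ is *triangular* if every $\mathbb R^{J_{>l}}$ is rational for it. Its $l$-th *piece* is the projection of $x\cap\mathbb R^{J_l\cup J_{>l}}$ to $\mathbb R^{J_l}$, which is a lattice in $\mathbb R^{J_l}$.

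A triangular lattice has a block triangular basis matrix whose diagonal blocks are any given bases of the pieces. The other blocks can be reduced modulo the pieces. This gives:

**(C)** If the pieces of a sequence of triangular lattices converge, then a subsequence converges to a triangular lattice having the limit pieces.

A *triangular pair* $(\Lambda,T)$ consists of a lattice $\Lambda$ and a $d\times d$ matrix $T$ such that:

* $T_{ji}=0$ unless $i$ lies in a later block than $j$;
* $(1-T)\Lambda$ is triangular.

The pieces of the pair are those of $(1-T)\Lambda$. An element $a\in A$ sends the pair to $(a\Lambda,aTa^{-1})$. It multiplies $T_{ji}$ by $a_j/a_i$ and acts diagonally on the pieces.

Suppose that $x$ is triangular and $g$ is close to $1$. Then $g\mathbb R^{J_{>l}}$ is a graph over $\mathbb R^{J_{>l}}$. For $j\in J_l$, define row $j$ of $T$ by
$$z_j=\sum_{i\in J_{>l}}T_{ji}z_i\qquad\text{for all }z\in g\mathbb R^{J_{>l}}.\tag{2}$$
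Then $(1-T)g$ preserves every $\mathbb R^{J_{>l}}$, so $(gx,T)$ is a triangular pair. As $g\to1$, the matrix $T$ tends to $0$ and the pieces tend to those of $x$.

**Lemma 7.** *Let $(\Lambda,T)$ be a triangular pair. Suppose that all nonzero vectors in its pieces have norm at least $\rho>0$, and that all entries of $T$ have absolute value at most $\varepsilon\le1$. Suppose there are a row $j$ and columns $p\ne q$ with*
$$|T_{jp}|\ge|T_{jq}|>0,\qquad |T_{ji}|\le|T_{jq}|\ \ (i\ne p),\qquad |T_{hq}|\le|T_{jq}|\ \ (\text{all }h).$$
*Then $\Lambda$ misses a box $\prod(0,t_i)$ of volume at least $c^d/\varepsilon$, where $c=\rho/(2d^2)$.*

*Proof.* Put $\alpha=|T_{jp}|$ and $\beta=|T_{jq}|$. Set $t_i=c$ for $i\notin\{j,p,q\}$, and choose the other sides as follows.

| Signs | $t_j$ | $t_p$ | $t_q$ |
|---|---|---|---|
| $T_{jp}<0$ | $c$ | $c/\varepsilon$ | $c$ |
| $T_{jp}>0,\ T_{jq}>0$ | $c\beta$ | $c/\varepsilon$ | $c/\beta$ |
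| $T_{jp}>0,\ T_{jq}<0$ | $c$ | $c\beta/\alpha$ | $c/\beta$ |

In each case the volume is at least $c^d/\varepsilon$, and $|T_{hi}|t_i\le c$ for all $h,i$.

Suppose that $z\in\Lambda$ lies in the box, and put $w=(1-T)z\neq0$. The first nonzero block of $w$ lies in a piece, so it has norm at least $\rho$.

If $h$ lies in the block of $j$ or in an earlier block, then $h\ne p,q$, and so $|w_h|\le dc<\rho$. All these coordinates must therefore vanish. In particular $w_j=0$, that is,
$$z_j=T_{jp}z_p+T_{jq}z_q+E,\qquad |E|\le(d-3)c\beta .$$
In the three cases this gives, respectively,
$$\alpha z_p\le dc\beta,\qquad \alpha z_p+\beta z_q\le dc\beta,\qquad \beta z_q\le dc\beta .$$
So $\|z\|\le dc$ in every case. Then $\|w\|\le d^2c<\rho$, a contradiction. ∎

**Corollary 8.** *No coordinate hyperplane is rational for a lattice in $\mathcal X$.*

*Proof.* Suppose that $\{z_j=0\}$ is rational for $x$, where $a_n\Lambda_n=g_nx$ and $g_n\to1$. Use the partition whose first block is $\{j\}$ and whose second block is the complement. Define $T_n\to0$ by (2).

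Only row $j$ of $T_n$ is nonzero. It is the equation of a rational hyperplane of $g_nx$, so by (N) it has $d-1\ge2$ nonzero entries. Apply Lemma 7 to the two largest in absolute value. The pieces converge, so $\rho$ can be fixed while $\varepsilon\to0$. We obtain empty boxes of unbounded volume for lattices of bounded covolume, contradicting Lemma 5. ∎

## 4. A closed orbit

We use two results from Tomanov–Weiss [TW], specialized to $\mathrm{SL}_d(\mathbb R)/\mathrm{SL}_d(\mathbb Z)$ for any $d\ge2$. In this case the first is due to Margulis.

**(TW1)** There is a compact set of lattices of covolume one that meets every $A$-orbit.

**(TW2)** If $Ax$ is closed, then the diagonal torus is defined over $\mathbb Q$ for the rational structure $\mathbb Qx$.

**Proposition 9.** *There are $x\in\mathcal X$ and a partition of $\{1,\dots,d\}$ into blocks $J$ of size two such that every $\mathbb R^J$ is rational for $x$. In particular, $d$ is even.*

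*Proof.* By (TW1), $\mathcal X$ is nonempty. By (TW1) and Zorn's lemma, it contains a minimal nonempty closed $A$-invariant set $Z$. Every orbit in $Z$ is dense in $Z$, so (B) shows that $Z$ is a single orbit $Ax$.

By (TW2), the diagonal matrices preserving $\mathbb Qx$ form a $\mathbb Q$-algebra $E$ with $E\otimes\mathbb R=\mathbb R^d$. Thus $E$ is a product of totally real fields. Each factor $F$ corresponds to a block $J$ of coordinates, indexed by its real embeddings. The subspace $\mathbb R^J$ is rational, being the image of an idempotent of $E$. Also, a finite-index subgroup $U$ of the totally positive units of $F$, acting trivially outside $J$, fixes $x$.

Corollary 8 excludes $|J|=1$. Suppose that $e=|J|\ge3$. We use the isolation method of [CS]; see also [LW].

*Step 1: a nonzero limit displacement.* Write $a_n\Lambda_n=(1+N_n)x$ with $N_n\to0$. After adjusting $a_n$, we may assume that $N_n$ has zero diagonal. By Dirichlet's theorem, $\log U$ is a lattice in
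$$Y=\Big\{y\in\mathbb R^J:\sum y_i=0\Big\}.$$
Conjugation by $\exp y$ multiplies the $(i,j)$ entry of a matrix by $\exp(y_i-y_j)$. Call the functional $y_i-y_j$ on $Y$ the *weight* of that entry.

For large $n$, the matrix $N_n$ has a nonzero entry of nonzero weight. If $e<d$, this follows from (N), applied to $(1+N_n)z$ for a nonzero $z\in x\cap\mathbb R^J$. If $e=d$, we only need $N_n\ne0$. But $N_n=0$ identifies $\mathcal O_n$ with the ring of diagonal matrices mapping $x$ into itself, which can happen for at most one $n$.

Let $\mathcal N$ be the set of subsequential limits of $u_nN_nu_n^{-1}$ with $u_n\in U$. It is closed and invariant under conjugation by $U$. If $N\in\mathcal N$ and $1+N$ is invertible, then $(1+N)x\in\mathcal X$.

For large $n$ the $U$-orbit of $N_n$ is unbounded, while $N_n\to0$. Each of a fixed finite set of generators of $U$ changes norms by a bounded factor. Hence $\mathcal N$ contains a nonzero matrix $N$.

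*Step 2: reduction to one weight.* The weights of the nonzero entries of $N$ satisfy no nontrivial linear relation with nonnegative coefficients $c_{ij}$. Otherwise $M\mapsto\prod|M_{ij}|^{c_{ij}}$ would be a continuous $U$-invariant function that is nonzero at $N$ and tends to zero along $N_n$. So these weights are nonzero and generate a pointed polyhedral cone.

The possible nonzero weights are $y_i-y_j$ and $\pm y_i$, with $i,j\in J$. Since $e\ge3$, distinct ones correspond to vectors of $Y$ with distinct sign patterns, so they lie on distinct rays.

Choose a weight $\chi$ on an extreme ray of the cone. Choose $y\in Y$ such that $\chi(y)=0$ and all other weights of $N$ are negative at $y$. Conjugate $N$ by elements $u_\nu\in U$ with $\log u_\nu=\nu y+O(1)$, and take a subsequential limit as $\nu\to\infty$. We obtain $0\ne N'\in\mathcal N$ whose nonzero entries all have weight $\chi$.

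*Step 3: uncountably many orbits.* The kernel of $\chi\circ\log$ on $U$ is trivial or lies in a proper subfield of $F$, where two embeddings agree. Thus $\chi(\log U)$ has rank at least $(e-1)-(e/2-1)>1$, so it is dense in $\mathbb R$. Therefore $tN'\in\mathcal N$ for all $t>0$, and $(1+tN')x\in\mathcal X$ for all small $t>0$.

However, only countably many matrices $g$ with diagonal entries $1$ have $gx$ in a given orbit $Ag_0x$. Indeed, such a matrix is $ag_0\sigma$, with $\sigma$ in the countable group $\operatorname{Aut}(x)$, and $\sigma$ determines $a$. So $\mathcal X$ contains uncountably many orbits, contradicting Lemma 6. ∎

This proves Theorem 2 in odd degree.

## 5. Even degree

Write $d=2k$ with $k\ge2$. For a planar lattice $\Gamma$, put
$$\delta(\Gamma)=\min_{0\ne v\in\Gamma}\|v\|\big/\sqrt{\operatorname{covol}\Gamma}.$$

**Lemma 10.** *There is $\delta_0>0$ with the following property. If $x\in\mathcal X$ is triangular for an ordered partition into blocks of size two, then all its pieces have $\delta\ge\delta_0$.*

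*Proof.* There are finitely many ordered partitions, so fix one. By rescaling the blocks, we may assume that all pieces have covolume one. Suppose that $l$ is the least index for which $\delta$ of the $l$-th piece is not bounded away from zero.

Take triangular lattices $x_\nu\in\mathcal X$ whose $l$-th pieces contain primitive vectors $v_\nu\to0$. Act on block $J_l$ by a positive diagonal matrix of determinant one, so that the larger coordinate of $v_\nu$ becomes $\pm1$. The other coordinate then tends to zero. The $l$-th pieces now stay in a compact set, since they have covolume one and a primitive vector of norm one. Move the other pieces into a compact set using (TW1).

By (C), we obtain a triangular $x\in\mathcal X$ whose $l$-th piece contains a standard basis vector $e_i$ with $i\in J_l$.

Put $J=J_1\cup\dots\cup J_{l-1}$, and let $I$ be its complement. Let $b_s$ act as $\operatorname{diag}(e^s,e^{-s})$ on each block in $J$, and trivially on $I$. By the minimality of $l$, Mahler's criterion and (C), the orbit $\{b_sx\}$ has compact closure. Every lattice in this closure is triangular, with the same $l$-th piece as $x$. So $\mathbb R^I$ and $\mathbb R^{\{i\}\cup J_{>l}}$ are rational for all of them.

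Take a minimal set for the flow $b_s$ in this closure, and a point $z$ in the open subset given by (B). The orbit of $z$ returns to this subset at arbitrarily large times. Hence $z$ is fixed by elements $\gamma=b_s\omega$ with $s$ arbitrarily large and $\omega$ in a fixed compact subset of $A$.

For large $s$, the eigenvalues of $\gamma$ on $\mathbb R^J$ differ from those on $\mathbb R^I$. The characteristic polynomial $P$ of $\gamma$ on $\mathbb R^I$ has integer coefficients, and $P(\gamma)$ has image $\mathbb R^J$. So $\mathbb R^J$ is rational for $z$. (If $l=1$ this is trivial.) Then $\mathbb R^{J\cup\{i\}\cup J_{>l}}$ is a rational coordinate hyperplane, contradicting Corollary 8. ∎

Now take $x$ from Proposition 9, with $a_n\Lambda_n=g_nx$ and $g_n\to1$. This lattice is triangular for every ordering of its blocks, and each ordering gives a matrix $T$ by (2). A row of $T$ depends only on the set of later blocks, and not on their order. Fix the first block $J_1$.

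**Proposition 11.** *For large $n$, each of the two rows indexed by $J_1$ has at most $k-1$ nonzero entries.*

*Proof.* Let $\varepsilon_n$ be the largest absolute value of an entry of $T$, over all orderings. Then $\varepsilon_n\to0$. By (N) and (2), every row outside the last block is nonzero, so $\varepsilon_n>0$.

Fix $p_1\in J_1$. We choose the order of the remaining blocks in stages, while moving the pair $(g_nx,T)$ by $A$. At the start of stage $l$, we have chosen blocks $J_h=\{p_h,\bar p_h\}$ for $h\le l$, and the following hold:

1. For every completion of the ordering, all entries have absolute value at most $\varepsilon_n$.
2. $|T_{p_hp_{h+1}}|=\varepsilon_n$ for all $h<l$.

During stage $l$, multiply coordinates $p_1,\dots,p_l$ by $e^s$ and coordinates $\bar p_1,\dots,\bar p_l$ by $e^{-s}$, with $s$ increasing from $0$. Call an entry *expanding* if its row is one of $p_1,\dots,p_l$ and its column is not. Expanding entries are multiplied by $e^s$ or $e^{2s}$. No other entry increases in absolute value, and the entries in condition 2 are unchanged.

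Stop at the first $s\ge0$ at which an expanding entry has absolute value $\varepsilon_n$.

* If this entry is in a row $p_h$ with $h<l$, that row now has two entries of absolute value $\varepsilon_n$. Call this a *collision*, and end the process.
* Otherwise it is in row $p_l$. Call its column $p_{l+1}$, let $J_{l+1}$ be the block containing it, and begin stage $l+1$.

For $l<k$ the stage does stop, because row $p_l$ is nonzero and all its nonzero entries are expanding. For $l=k$, row $p_k$ is zero. So either a collision occurs at some stage, or all expanding entries at stage $k$ are zero. In the latter case, row $p_1$ is supported on $p_2,\dots,p_k$. This proves the claim, since the action of $A$ does not change which entries vanish.

It remains to exclude collisions for infinitely many $n$. Suppose they occur. Complete the ordering arbitrarily, and pass to a subsequence on which it is constant. For each $n$ we have a continuous path of triangular pairs, with lattices in $A\Lambda_n$, ending in a collision. Along the path, all entries have absolute value at most $\varepsilon_n$. The covolumes of the pieces are constant along the path, and they tend to those of $x$ as $n\to\infty$.

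We claim that for large $n$, all pieces along the path have $\delta>\delta_0/2$. This holds at the start of the path, by Lemma 10 applied to $x$. If the claim fails for infinitely many $n$, take the first point at which the least value of $\delta$ equals $\delta_0/2$. By Mahler's criterion and (C), the corresponding lattices $(1-T)\Lambda$ have a subsequence converging to a triangular lattice, one of whose pieces has $\delta=\delta_0/2$. Since $T\to0$, this limit lies in $\mathcal X$. That contradicts Lemma 10 and proves the claim.

Thus Lemma 7 applies at the collision, with $\rho$ independent of $n$ and $\varepsilon=\varepsilon_n\to0$. The covolumes are bounded, so this contradicts Lemma 5. ∎

**Proof of Theorems 1 and 2.** Let $n$ be large and put $W_n=g_n\mathbb R^{J_{>1}}$. This is a proper rational subspace for $g_nx$. By (N), it contains no standard basis vector. So each of the $2k-2$ columns in $J_{>1}$ has a nonzero entry in one of the two rows indexed by $J_1$. By Proposition 11, these two rows have disjoint supports, each of size exactly $k-1$.

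Suppose that $k\ge3$. Use the two-block partition $(J_1,J_{>1})$, whose matrix $T$ consists of just these two rows. Apply Lemma 7 to the two entries of largest absolute value in one row. The column hypothesis holds because the supports are disjoint. As in Corollary 8, this contradicts Lemma 5.

So $k=2$ and $d=4$. After renumbering the coordinates,
$$W_n=\{z:\ z_1=tz_3,\ z_2=t'z_4\}\qquad\text{with } tt'\ne0 .$$
The diagonal matrices preserving $W_n$ form a two-dimensional algebra. Now $a_n^{-1}W_n=W\otimes\mathbb R$ for a $\mathbb Q$-plane $W$ in the fraction field $K_n$. The subfield
$$F=\{\xi\in K_n:\xi W\subset W\}$$
is defined by rational linear equations, so $F\otimes\mathbb R$ is that algebra. Thus $[F:\mathbb Q]=2$.

This proves Theorem 2. Theorem 1 is the case of maximal orders with $m=1$. ∎

## 6. The quartic exception

Let $F=\mathbb Q(\sqrt5)$ and $\varphi=(1+\sqrt5)/2$, and denote conjugation in $F$ by a prime. We use Maass's theorem [Ma] that every totally positive element of $\mathcal O_F$ is a sum of three squares in $\mathcal O_F$.

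For integers $a,b\ge2$, put
$$u=\varphi^a,\qquad v=\varphi^{-b},\qquad t=\frac{\varphi^2+u^2-v^2}{\varphi},\qquad f(X)=X^2-tX+u^2 .$$
Then $f\in\mathcal O_F[X]$, and both $f(0)=u^2$ and $f(\varphi)=v^2$ are units. Let $\theta$ be a root of $f$, and put $\eta=\theta-\varphi$.

**Proposition 12.** *The ring $\mathcal O=\mathcal O_F[\theta]$ is a totally real quartic order, and $\theta,\eta$ are totally positive units. The form*
$$\sum_{i=1}^3\big(X_i^2+\theta Y_i^2+\eta Z_i^2+\theta\eta W_i^2\big)$$
*is universal over $\mathcal O$.*

*Proof.* At the identity embedding of $F$, we have $\varphi(t-2u)=(u-\varphi)^2-v^2>0$. So $t/2>u>\varphi$. Since $f(\varphi)>0$, the polynomial has two distinct real roots greater than $\varphi$.

At the other embedding,
$$t'=\varphi\big(\varphi^{2b}-\varphi^{-2a}-\varphi^{-2}\big)>2>2|u'| .$$
So there are two distinct positive roots, while $\varphi'<0$.

If the roots lay in $F$, they would be totally positive units greater than $1$. Their conjugates would then be less than $1$, contradicting $t'>2$. This proves the first sentence of the proposition.

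Above the $i$-th embedding of $F$ lie two embeddings $\sigma_i^\pm$ of $F(\theta)$. Label them so that $\sigma_i^+(\theta)>\sigma_i^-(\theta)$. For totally positive $\alpha$, put
$$s(\alpha)=\left(\log\frac{\sigma_1^+\alpha}{\sigma_1^-\alpha},\ \log\frac{\sigma_2^+\alpha}{\sigma_2^-\alpha}\right).$$
Write $s(\theta)=(p_1,p_2)$ and $s(\eta)=(q_1,q_2)$. Since $\varphi>0>\varphi'$, we have
$$0<p_1<q_1,\qquad 0<q_2<p_2 .$$

We claim that every point of $\mathbb R^2$ has a translate under $\mathbb Zs(\theta)+\mathbb Zs(\eta)$ in the rectangle $\mathcal R=[0,q_1]\times[0,p_2]$. The linear form $\ell$ with $\ell(s(\theta))=\ell(s(\eta))=1$ has positive coefficients. Choose a translate $(y_1,y_2)$ in the closed positive quadrant with $\ell$ minimal.

If $y_1>q_1$, repeatedly add $s(\theta)-s(\eta)$ until $p_1<y_1\le q_1$. This preserves $\ell$ and keeps the point in the quadrant. Then $y_2<p_2$, since otherwise we could subtract $s(\theta)$ and lower $\ell$. The case $y_2>p_2$ is symmetric. This proves the claim.

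Next,
$$\mathcal R=\big([0,p_1]\times[0,p_2]\big)\cup\big([0,q_1]\times[0,q_2]\big)\cup\big([p_1,q_1]\times[q_2,p_2]\big).$$
Each of these three rectangles has opposite corners $s(\beta)$ and $s(\gamma)$, for two distinct elements $\beta,\gamma\in\{1,\theta,\eta\}$. Any two of $1,\theta,\eta$ form an $\mathcal O_F$-basis of $\mathcal O$, because $\varphi$ is a unit.

Let $\alpha\in\mathcal O$ be totally positive. Choose $w=\theta^i\eta^j$ such that $s(\alpha/w)$ lies in one of the three rectangles. With the corresponding $\beta,\gamma$, write
$$\alpha=\lambda\,w\beta+\mu\,w\gamma,\qquad\lambda,\mu\in\mathcal O_F .$$
Above each embedding of $F$, the positive vector $\alpha/w\in\mathbb R^2$ lies in the sector spanned by $\beta$ and $\gamma$. So $\lambda$ and $\mu$ are totally nonnegative, and each is a sum of three squares.

Finally, reduce the exponents of $\theta$ and $\eta$ modulo $2$. This writes $w\beta$ and $w\gamma$ as squares of units times two different members of $\{1,\theta,\eta,\theta\eta\}$. Hence the form represents $\alpha$. ∎

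**Proof of Theorem 3.** Different pairs $(a,b)$ give different solutions of the unit equation $\theta-\eta=\varphi$. By Siegel's theorem, this equation has only finitely many solutions in units of any one number field. So infinitely many fields occur in Proposition 12. ∎

**Remark.** The discriminant of $f$ is $\varphi^{-2}\prod_{\pm,\pm}(\varphi\pm u\pm v)$. Whenever this element is squarefree in $\mathcal O_F$, the order is maximal and $R(F(\theta))\le12$. For example, $a=b=2$ gives a unit times $11\sqrt5$, and a field of discriminant $15125$. We expect infinitely many squarefree values. That would show that Theorem 1 itself fails for general quartic fields.

## References

[BH] M. Bhargava, J. Hanke, *Universal quadratic forms and the 290-theorem*, preprint.

[BK] V. Blomer, V. Kala, *Number fields without n-ary universal quadratic forms*, Math. Proc. Cambridge Philos. Soc. 159 (2015).

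[Ca] J. W. S. Cassels, *Rational Quadratic Forms*, Academic Press, 1978.

[CS] J. W. S. Cassels, H. P. F. Swinnerton-Dyer, *On the product of three homogeneous linear forms and indefinite ternary quadratic forms*, Philos. Trans. Roy. Soc. London A 248 (1955).

[DR] J. DeBenedetto, J. Rouse, *Quadratic forms representing all integers coprime to 3*, arXiv preprint, 2016.

[Ka] V. Kala, *Number fields without universal quadratic forms of small rank exist in most degrees*, Math. Proc. Cambridge Philos. Soc. 174 (2023).

[Ki] B. M. Kim, *Universal octonary diagonal forms over some real quadratic fields*, Comment. Math. Helv. 75 (2000).

[KKOY] V. Kala, S. D. Kominers, M. Oller, P. Yatsyna, *Kitaoka's Conjecture on universal quadratic forms is true*, arXiv:2611.37744.

[KKP] B. M. Kim, M.-H. Kim, D. Park, *Real quadratic fields admitting universal lattices of rank 7*, J. Number Theory 233 (2022).

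[KM] V. Kala, S. H. Man, *Sails for universal quadratic forms*, arXiv:2403.18390.

[KT] V. Kala, M. Tinková, *Universal quadratic forms, small norms and traces in families of number fields*, Int. Math. Res. Not. (2023).

[KY1] V. Kala, P. Yatsyna, *Lifting problem for universal quadratic forms*, Adv. Math. 377 (2021).

[KY2] V. Kala, P. Yatsyna, *On Kitaoka's conjecture and lifting problem for universal quadratic forms*, Bull. Lond. Math. Soc. 55 (2023).

[KYZ] V. Kala, P. Yatsyna, B. Żmija, *Real quadratic fields with a universal quadratic form of given rank have density zero*, arXiv:2302.12080.

[LW] E. Lindenstrauss, B. Weiss, *On sets invariant under the action of the diagonal group*, Ergodic Theory Dynam. Systems 21 (2001).

[Ma] H. Maass, *Über die Darstellung total positiver Zahlen des Körpers $R(\sqrt5)$ als Summe von drei Quadraten*, Abh. Math. Sem. Hamburg 14 (1941).

[Man] S. H. Man, *Minimal rank of universal lattices and number of indecomposable elements in real multiquadratic fields*, arXiv:2307.04908.

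[Ol] M. Oller, *Lower bounds on ranks of universal quadratic forms through geometry-of-numbers*, arXiv:2611.17965.

[TW] G. Tomanov, B. Weiss, *Closed orbits for actions of maximal tori on homogeneous spaces*, Duke Math. J. 119 (2003), 367–392.

[Y1] P. Yatsyna, *A lower bound for the rank of a universal quadratic form with integer coefficients in a totally real field*, Comment. Math. Helv. 94 (2019).

[Y2] P. Yatsyna, *Universal quadratic forms have unbounded rank in every degree*, arXiv:2611.39917.
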